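\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newcommand{\bx}{\boldsymbol{\xi}}
\newcommand{\cH}{\mathcal H}
\newcommand{\cN}{\mathcal N}
\newcommand{\e}{\varepsilon}
\newcommand{\D}{\mathbb D}
\newcommand{\Ree}{\operatorname{Re}}
\newcommand{\HS}{\mathrm{HS}}

\begin{document}

\title[Uniform distribution of stable vortex equilibria]{Uniform distribution of stable point-vortex equilibria on closed surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that an equilibrium of $N$ point-vortices on a closed surface, with Morse index $m$ and strengths of arbitrary signs, is uniformly distributed down to the scale $\sqrt{(1+m)/N}$. For co-rotating vortices, every linearly stable equilibrium is uniform down to the optimal scale $N^{-1/2}$, and its energy is within $O(N)$ of the minimum. On the round sphere, every local minimizer of the logarithmic energy gives a polynomial with polynomially bounded condition number, and the elliptic Fekete points attain the optimal order $\sqrt N$.
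\end{abstract}
\maketitle

\section{Introduction}

Fix a closed connected surface $\Sigma$ with a smooth metric $g$ of area $|\Sigma|=1$. Let $G$ be its Green's function, so that $-\Delta_gG(\cdot,p)=\delta_p-1$ and $G(\cdot,p)$ has mean zero. Our subject is the set of critical points of
\begin{equation}\label{H}
\cH(\bx)=\sum_{j\neq k}\Gamma_j\Gamma_kG(\xi_j,\xi_k)-\sum_{i=1}^\ell\alpha_i\sum_{j=1}^N\Gamma_jG(\xi_j,p_i)+\sum_{j=1}^Nh_j(\xi_j),
\end{equation}
where $\bx=(\xi_1,\dots,\xi_N)$ consists of $N\ge2$ distinct points of $\Sigma\setminus\{p_1,\dots,p_\ell\}$.

\medskip
If $\Sigma$ is oriented and $J$ is the rotation by a right angle, these critical points are the equilibria of
\begin{equation}\label{dyn}
\Gamma_j\,\partial_t\xi_j=J\nabla_{\xi_j}\cH(\bx),\qquad j=1,\dots,N.
\end{equation}
This is the model for $N$ point-vortices of strengths $\Gamma_j$ in an ideal fluid, in the presence of fixed vortices of strengths $-\alpha_i/2$ at the points $p_i$. The Kirchhoff--Routh function is the case in which $\ell=0$ and $h_j$ is $\Gamma_j^2$ times the Robin function. We write
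$$
Z=\{\xi_1,\dots,\xi_N\},\qquad\omega=\sum_j\Gamma_j\delta_{\xi_j},\qquad\Gamma=\sum_j\Gamma_j,\qquad\psi=\sum_j\Gamma_jG(\cdot,\xi_j).
$$
Thus $\psi$ is the stream function, and $|\nabla\psi|$ measures the speed induced by the free vortices. We assume throughout that, for some $\Lambda\ge1$,
\begin{equation}\label{ass}
\Lambda^{-1}\le|\Gamma_j|\le\Lambda,\qquad\|h_j\|_{C^2}\le\Lambda,\qquad\ell\le\Lambda,\qquad|\alpha_i|\le\Lambda .
\end{equation}
Unless stated otherwise, the positive constants $c,C$ depend only on $(\Sigma,g)$ and $\Lambda$. In particular they do not depend on $N$ or on the positions $p_i$.

\medskip
Critical points of \eqref{H} were found by D'Aprile and Esposito \cite{DE} through a max-min scheme. Ahmedou, Bartsch and Fiernkranz \cite{ABF} then treated free vortices of both signs. These results do not say where the vortices lie, or which equilibria are stable. Both questions are as old as the study of vortex crystals (see \cite{ANSTV}). Computations for identical vortices and for related systems of charges (\cite{CZ,EH,RSZ}) find a great many stable configurations, whose number appears to grow exponentially with $N$, and all of them look uniform.

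The rigorous theory of this uniformity concerns \emph{global} minimizers. We refer to \cite{RSZ,Dra} for separation on the sphere, and to \cite{AOC,LOC,RNS,AS} for equidistribution at small scales. These proofs compare the minimizer with distant competitors, so they do not apply to metastable states. For general critical points there is a limiting equation for the vorticity (\cite{SaSe}), but it allows concentration on curves. In the Ginzburg--Landau setting, such concentration is not excluded by passing to the limit in the second inner variation (\cite{Rod}).

\medskip
We show that no global minimality is needed: the Morse index alone determines a scale above which an equilibrium is uniform. Denote by $d$ the distance, by $B_r(x)$ the geodesic balls, and set $\partial_\e\Omega=\{x:d(x,\partial\Omega)<\e\}$. The first theorem requires neither orientability nor any condition on the signs.

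\begin{theorem}\label{th1}
Let $\bx$ be a critical point of $\cH$ whose Hessian has $m$ negative eigenvalues, and let $\e=\sqrt{(1+m)/N}$. Then
\begin{equation}\label{vel}
\int_{B_\e(x)}|\nabla\psi|\le CN\e^3\qquad\text{for all }x\in\Sigma,
\end{equation}
and for every Borel set $\Omega\subset\Sigma$
\begin{equation}\label{disc}
\big|\omega(\Omega)-\Gamma|\Omega|\big|\le CN|\partial_\e\Omega|.
\end{equation}
Every ball of radius $C\e$ contains a vortex, and $N\le C(1+m+|\Gamma|)$.
\end{theorem}

\noindent So equilibria of index $o(N)$ equidistribute. The last inequality shows that equilibria with $\Gamma=0$ have index at least $cN-1$.

\medskip
Now let $\Sigma$ be oriented and all $\Gamma_j>0$. We call an equilibrium \emph{stable} if the linearization of \eqref{dyn} has purely imaginary spectrum. This is the weakest of the usual notions. It holds for Lyapunov stable equilibria, and for critical points with non-negative Hessian, in particular for local minimizers.

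\begin{theorem}\label{th2}
Let $\Sigma$ be oriented, let all $\Gamma_j>0$, and let $\bx$ be a stable equilibrium. Then:
\begin{enumerate}
\item[(a)] $d(\xi_j,\xi_k)\ge cN^{-1/2}$ for $j\ne k$, and $d(x,Z)\le CN^{-1/2}$ for all $x\in\Sigma$;
\item[(b)] \eqref{vel} and \eqref{disc} hold with $\e=N^{-1/2}$, and $|\nabla\psi(x)|\le C/d(x,Z)$.
\end{enumerate}
If in addition $\ell=0$, then:
\begin{enumerate}
\item[(c)] $\big|\cH(\bx)+\frac{\log N}{4\pi}\sum_j\Gamma_j^2\big|\le CN$, and hence $\cH(\bx)\le\min\cH+CN$;
\item[(d)] if $x\notin Z$ and $\xi_j$ is a vortex nearest to $x$, then
\begin{equation}\label{pot}
\Big|\psi(x)+\frac{\Gamma_j}{2\pi}\log\big(\sqrt N\,d(x,\xi_j)\big)\Big|\le C\log N .
\end{equation}
\end{enumerate}
\end{theorem}

\noindent Both orders in (a) are optimal for any configuration of $N$ points. By (b), the circulation in a ball of radius $r$ differs from its mean value by $O(1+r\sqrt N)$.

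For global minimizers the logarithm in (d) can be removed. The stream function then obeys the same bound as that of a perfect periodic lattice.

\begin{theorem}\label{th3}
Let $\Sigma$ be oriented, let all $\Gamma_j>0$ and $\ell=0$. If $\bx$ minimizes $\cH$, then the left hand side of \eqref{pot} is at most $C$.
\end{theorem}

Consider finally identical vortices on the unit sphere $\mathbb S^2\subset\mathbb R^3$, with $\ell=0$ and $h_j=0$. Up to constants, $\cH$ is then the logarithmic energy
$$\mathcal E(\bx)=-\sum_{j\ne k}\log|\xi_j-\xi_k|,$$
whose minimizers are the elliptic Fekete points. Shub and Smale \cite{ShSm} were led to $\mathcal E$ by the search for well-conditioned polynomials. If the roots of a polynomial are the stereographic images of the $\xi_j$, its normalized condition number is (\cite{ShSm,BEMO})
\begin{equation}\label{mu}
\mu(\bx)=\frac{\sqrt{N(N+1)}}2\,\max_j\frac{\big(\int_{\mathbb S^2}\prod_k|x-\xi_k|^2\,d\sigma(x)\big)^{1/2}}{\prod_{k\ne j}|\xi_j-\xi_k|},
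\end{equation}
where $\sigma$ is the uniform probability measure. They proved that $\mu\le\sqrt{N(N+1)}$ at the Fekete points, and that $\mu$ is polynomially bounded whenever $\mathcal E\le\min\mathcal E+O(\log N)$. Finding configurations with such an energy in polynomial time is Smale's seventh problem (\cite{Sma}).

Beltr\'an, Etayo, Marzo and Ortega-Cerd\`a \cite{BEMO} showed that $\mu\ge c\sqrt N$ always, and they constructed special configurations with $\mu\le C\sqrt N$. As far as we know, the order of $\mu$ at the Fekete points was not known, and no polynomial bound was known at local minimizers. We also consider the Lebesgue constant of interpolation at $Z$,
$$\mathcal L(\bx)=\max_{x\in\mathbb S^2}\sum_j\prod_{k\ne j}\frac{|x-\xi_k|}{|\xi_j-\xi_k|},$$
for which minimality gives the classical bound $\mathcal L\le N$.

\begin{theorem}\label{th4}
There are absolute constants $c,C>0$ such that:
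\begin{itemize}
\item every critical point of $\mathcal E$ with non-negative Hessian satisfies
$$\mathcal E(\bx)\le\min\mathcal E+CN,\qquad\mu(\bx)\le N^C;$$
\item every minimizer of $\mathcal E$ satisfies
$$c\sqrt N\le\mu(\bx)\le C\sqrt N,\qquad c\sqrt N\le\mathcal L(\bx)\le C\sqrt N.$$
\end{itemize}
\end{theorem}

\begin{remark}\label{rem}
Theorem \ref{th4} does not solve Smale's problem. It shows that the purpose of that problem, a polynomial bound for $\mu$, is served by every local minimizer. Our constants come from a compactness argument and are not explicit. We do not know whether the dependence on $m$ in Theorem \ref{th1} is sharp for $1\ll m\ll N$.
\end{remark}

\begin{example}
By symmetry, a regular $N$-gon on the equator of $\mathbb S^2$ is a critical point of $\mathcal E$. It leaves two hemispheres empty, and its energy exceeds the minimum by an amount of order $N^2$. So the dependence on the index in Theorem \ref{th1}, and the stability assumption in Theorem \ref{th2}, cannot be dropped.
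\end{example}

The proofs have two main steps. First, we test the second variation at the scale of single vortices and obtain an upper bound for their density. For positive index this uses a double commutator, modelled on the rank-one identity of the Calogero--Moser system (\cite{KKS}). For stable equilibria it uses the triangular form of a matrix, in the spirit of \cite{Kah}. The link between stability and minimality for planar co-rotating vortices is due to Roberts \cite{Rob}, and the constancy of the Laplacian of $\mathcal E$ was exploited in \cite{Bel}.

Second, we show that an upper density bound and the equilibrium equations force uniformity, by descending through the scales. For minimizers such a descent appears in \cite{RNS,AS}. Here it rests on the symmetrization of Delort and Schochet (\cite{Del,Sch}), and on Caffarelli's non-degeneracy argument for obstacle problems (cf.\ \cite{CS}). The use of the stress tensor in the proof of (d) follows \cite{SaSe}.

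\medskip
Section 2 contains the analysis of the second variation. There we derive Theorems \ref{th1}--\ref{th3} from a decay property, whose proof occupies Section 3. Theorem \ref{th4} is deduced in Appendix A.

\section{A counting argument and the role of the second variation}

We first fix coordinates. From a finite isothermal atlas and affine changes of variable we obtain $r_0\in(0,1)$, smaller than the injectivity radius, with the following property. Each $x\in\Sigma$ is the origin of a chart $\{|z|<4r_0\}\subset\mathbb C$, the \emph{chart at $x$}, in which
\begin{equation}\label{chart}
\begin{gathered}
g=e^{2\phi}|dz|^2,\qquad\phi(0)=0,\qquad\tfrac12\le e^\phi\le2,\\
G(z,w)=-\frac1{2\pi}\log|z-w|+R(z,w).
\end{gathered}
\end{equation}
The functions $\phi$ and $R$ are smooth, with bounds independent of $x$. In particular $|\nabla^kG|\le Cd^{-k}$ for $k=1,2,3$, and $\|\nabla\psi\|_{L^1}\le CN$.

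Since $-\Delta_g\psi=\omega-\Gamma$, every Lipschitz function $\varphi$ satisfies
\begin{equation}\label{weak}
\int\varphi\,d\omega-\Gamma\int\varphi=\int\nabla\varphi\cdot\nabla\psi .
\end{equation}
Let $\psi_j=\psi-\Gamma_jG(\cdot,\xi_j)$. At a critical point we have
$$2\Gamma_j\nabla\psi_j(\xi_j)=\Gamma_j\sum_i\alpha_i\nabla G(\cdot,p_i)(\xi_j)-\nabla h_j(\xi_j).$$
Hence, in any of our charts in which $\xi_j$ has a coordinate $z_j$,
\begin{equation}\label{force}
\Big|\nabla\Big(\psi+\frac{\Gamma_j}{2\pi}\log|\cdot-z_j|\Big)(z_j)\Big|\le C+C\sum_{i=1}^\ell\frac1{d(\xi_j,p_i)} .
\end{equation}
We write $\cN(\Omega)$ for the number of vortices in $\Omega$. The following result will be proved in the next Section.

\begin{proposition}\label{key}
Let $M\ge1$ and $N^{-1/2}\le\e\le2$. Let $\bx$ be a critical point of $\cH$ such that $|\Gamma|\ge N/M$ and
\begin{equation}\label{dens}
\cN(B_r(x))\le MN(r^2+\e^2)\qquad\text{for all }x\in\Sigma,\ r>0 .
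\end{equation}
Then \eqref{vel} holds, with $C$ depending also on $M$.
\end{proposition}

\begin{lemma}\label{conseq}
Let $N^{-1/2}\le\e\le2$. Then \eqref{vel} and \eqref{dens} imply \eqref{disc}. If also $|\Gamma|\ge N/M$, then $d(x,Z)\le C\e$ for all $x$. The constants depend on $M$ and on the constant in \eqref{vel}.
\end{lemma}

\begin{proof}
We may assume $\partial\Omega\neq\emptyset$. Take a maximal $\e$-separated subset of $\partial\Omega$, and let $q$ be its cardinality. The balls of radius $\e/2$ around its points are disjoint and lie in $\partial_\e\Omega$, so $q\e^2\le C|\partial_\e\Omega|$. The balls of radius $2\e$ cover $\partial_\e\Omega$. Therefore
$$\cN(\partial_\e\Omega)+\e^{-1}\int_{\partial_\e\Omega}|\nabla\psi|\le CqN\e^2\le CN|\partial_\e\Omega| .$$
Let $\varphi=(1-d(\cdot,\Omega)/\e)_+$. Outside $\partial_\e\Omega$ it equals the characteristic function of $\Omega$, and its gradient vanishes a.e.\ there. So \eqref{weak} gives \eqref{disc}.

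Now take $\Omega=B_r(x)$ with $r=d(x,Z)$. Then $\omega(\Omega)=0$ and $|\partial_\e\Omega|\le C\e(r+\e)$. Hence $|\Gamma|r^2\le CN\e(r+\e)$, which gives $r\le C\e$.
\end{proof}

It remains to verify \eqref{dens}. Let $Q$ be the Hessian of $\cH$ at a critical point. Since $\Delta_gG(\cdot,p)=1$ away from $p$,
\begin{equation}\label{lap}
\Delta_{\xi_j}\cH=2\Gamma_j\Gamma+O(1).
\end{equation}
Suppose that the vortices $\xi_j$, $j\in I$, lie in one chart, and let $v\in\mathbb C^I$ be a variation of these vortices only. The second derivative of $\log|z|$ in the direction $a$ is $-\Ree(a^2/z^2)$. By \eqref{chart} and \eqref{lap},
\begin{equation}\label{Q}
Q(v)=-\frac1\pi\Ree\sum_{j,k\in I}A_{jk}\,\Gamma_jv_j\,\Gamma_kv_k+\sum_{j\in I}b_j|v_j|^2+E(v).
\end{equation}
Here $A_{jk}=(z_j-z_k)^{-2}$ for $j\ne k$, we have $|b_j|\le C(|\Gamma|+1)$, and $E$ is a real quadratic form with bounded coefficients. The numbers $A_{jj}$ collect the trace-free parts of the diagonal blocks. We shall need no information on them.

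\subsection{The case of an arbitrary Morse index}

\begin{lemma}\label{matrix}
There are absolute constants $c_0,n_0>0$ with the following property. Let $z_1,\dots,z_n$ be distinct points in a disc of radius $r$, with $n\ge n_0$. Let $A$ be any matrix with $A_{jk}=(z_j-z_k)^{-2}$ for $j\ne k$. Then at least $c_0n$ singular values of $A$ exceed $c_0n/r^2$.
\end{lemma}

\begin{proof}
By scaling, let the disc be $\{|z|\le1\}$. Let $\beta<1/32$ be a small absolute constant, and define $s$ by $s^{-2}=\beta^2n/50$. Then $s\le1$ if $n\ge n_0:=50\beta^{-2}$. Averaging over translations, we find a square lattice $L$ of mesh $s$ such that the set
$$I=\{j:\ \beta s\le\operatorname{dist}(z_j,L)\le2\beta s\}$$
has at least $3\pi\beta^2n\ge9\beta^2n$ elements. Define
$$f(z)=\sum_{\lambda\in L,\ |\lambda|\le2}\Big(\frac s{z-\lambda}\Big)^3 .$$
The sum has $p\le25s^{-2}$ terms. For $j\in I$ the nearest lattice point occurs in the sum, and the other terms contribute $O(1)$ to $f(z_j)$ and $O(1/s)$ to $f'(z_j)$. So for $\beta$ small enough
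$$|f(z_j)|\le2\beta^{-3},\qquad|f'(z_j)|\ge\frac{\beta^{-4}}{8s}\qquad(j\in I).$$

Restrict all matrices to the indices in $I$, and let $F=\operatorname{diag}(f(z_j))$. The matrix $[F,[F,A]]=F^2A-2FAF+AF^2$ has entries $(f(z_j)-f(z_k))^2A_{jk}$. Consequently
$$[F,[F,A]]=\big(\kappa(z_j,z_k)\big)_{j,k}-\operatorname{diag}\big(f'(z_j)^2\big),\qquad\kappa(z,w)=\Big(\frac{f(z)-f(w)}{z-w}\Big)^2 .$$
The function $f$ is rational of degree $3p$. If $f_0$ is its denominator, then $f_0(z)^2f_0(w)^2\kappa(z,w)$ is a polynomial of degree less than $6p$ in $z$. So the first matrix on the right has rank at most $6p\le3\beta^2n$.

Let $q$ be the number of singular values of the original matrix $A$ exceeding $s^{-2}$. Write $A=A'+A''$ with $\|A'\|\le s^{-2}$ and $\operatorname{rank}A''\le q$. Then
$$\|[F,[F,A']]\|\le16\beta^{-6}s^{-2}<\min_{j\in I}|f'(z_j)|^2,$$
so that $\operatorname{diag}(f'(z_j)^2)+[F,[F,A']]$ is invertible. This matrix equals $(\kappa(z_j,z_k))-[F,[F,A'']]$, whose rank is at most $3\beta^2n+3q$. Thus $q\ge2\beta^2n$, and we can take $c_0=\beta^2/50$.
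\end{proof}

\begin{lemma}\label{count}
At a critical point of Morse index $m$,
$$\cN(B_r(x))\le C(1+m+|\Gamma|r^2)\qquad\text{for all }x\in\Sigma,\ r>0.$$
\end{lemma}

\begin{proof}
By a finite covering we may assume $r\le r_0$. We may also assume $n:=\cN(B_r(x))\ge n_0$. Apply \eqref{Q} to these $n$ vortices, which lie in $\{|z|<2r\}$ in the chart at $x$.

The matrix $A$ is complex symmetric. By Takagi's factorization, the eigenvalues of the real quadratic form $\Ree\sum A_{jk}w_jw_k$ are plus and minus the singular values of $A$. By Lemma \ref{matrix}, the first term in \eqref{Q} is therefore at most $-t|v|^2$ on a real subspace of dimension at least $c_0n$, where $t=cn/r^2$.

The Hilbert--Schmidt norm of $E$ is at most $Cn$. So $E$ has at most $Cn^2/t^2\le C$ eigenvalues larger than $t/2$. On a subspace of dimension at least $c_0n-C$ we thus have
$$Q(v)\le\big(-t/2+C|\Gamma|+C\big)|v|^2 .$$
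Hence either $t\le C(|\Gamma|+1)$ or $c_0n-C\le m$. In both cases the claim follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th1}]
Since $m\le2N$, we have $\e\le2$. Lemma \ref{count} gives \eqref{dens} with $M=C$, and also $N\le C(1+m+|\Gamma|)$. By the latter, either $|\Gamma|\ge cN$ or $\e\ge c$. In the first case we apply Proposition \ref{key} and Lemma \ref{conseq}. In the second case \eqref{vel} follows from $\|\nabla\psi\|_{L^1}\le CN$, then \eqref{disc} follows from Lemma \ref{conseq}, and the covering statement is trivial.
\end{proof}

\subsection{The case of stable equilibria}\label{substable}
From now until the end of this Section, $\Sigma$ is oriented, all $\Gamma_j>0$, and $\e=N^{-1/2}$. Note that $\Gamma\ge N/\Lambda$.

On $\bigoplus_jT_{\xi_j}\Sigma$ we use the scalar product $\langle v,w\rangle=\sum_j\Gamma_j\,g(v_j,w_j)$. Write $Q(v)=\langle\mathsf Hv,v\rangle$ with $\mathsf H$ symmetric. The linearization of \eqref{dyn} is $\partial_tv=J\mathsf Hv$. If $\mathsf H\ge0$, the non-zero eigenvalues of $J\mathsf H$ are those of the antisymmetric operator $\mathsf H^{1/2}J\mathsf H^{1/2}$, so the equilibrium is stable, as stated in the Introduction.

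Split $\mathsf H=\mathsf B+\mathsf S$, where $\mathsf B=\frac12(\mathsf H-J\mathsf HJ)$ commutes with $J$ and $\mathsf S$ anticommutes with $J$. Both operators are symmetric, and
\begin{equation}\label{B}
\langle\mathsf Bv,v\rangle=\tfrac12\big(Q(v)+Q(Jv)\big),\qquad\mathsf B=\Gamma\,\mathrm{Id}+\mathsf P,
\end{equation}
where all $2\times2$ blocks of $\mathsf P$ are bounded by $C$. For the diagonal blocks this is \eqref{lap}. For two vortices at distance at least $r_0$ it is clear. For two closer vortices it follows from \eqref{Q}, because the first term there changes sign under $v\mapsto Jv$.

\begin{lemma}\label{sep}
At a stable equilibrium, $\|\mathsf H\|\le CN$ and $d(\xi_j,\xi_k)\ge c\e$ for $j\ne k$.
\end{lemma}

\begin{proof}
By \eqref{B}, $\|\mathsf P\|_{\HS}\le CN$ and $\|\mathsf B\|\le CN$. Moreover
$$(J\mathsf H)^2=(\mathsf S-\mathsf B)(\mathsf S+\mathsf B)=(\mathsf S^2-\mathsf B^2)+[\mathsf S,\mathsf P],$$
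where the first term is symmetric and the second is antisymmetric. By stability, the eigenvalues of $(J\mathsf H)^2$ are real and non-positive. In a suitable orthonormal basis of the complexification we thus have $(J\mathsf H)^2=\mathsf D+\mathsf U$, with $\mathsf D\le0$ diagonal and $\mathsf U$ strictly upper triangular. Hence
$$\mathsf S^2-\mathsf B^2=\mathsf D+\tfrac12(\mathsf U+\mathsf U^*),\qquad[\mathsf S,\mathsf P]=\tfrac12(\mathsf U-\mathsf U^*).$$
Since $\|\mathsf U+\mathsf U^*\|_{\HS}=\|\mathsf U-\mathsf U^*\|_{\HS}$, we get
$$\|\mathsf S\|^2\le\|\mathsf B\|^2+\|[\mathsf S,\mathsf P]\|_{\HS}\le CN^2+CN\|\mathsf S\| .$$
So $\|\mathsf S\|\le CN$, and then $\|\mathsf H\|\le CN$. By \eqref{Q}, the $(j,k)$ block of $\mathsf H$ has norm at least $c\,d(\xi_j,\xi_k)^{-2}-C$. This gives the separation.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th2}]
Separation implies \eqref{dens} with $M=C$. Proposition \ref{key} and Lemma \ref{conseq} then give (a), \eqref{vel} and \eqref{disc}. If $N$ is bounded, the remaining claims, as well as Theorem \ref{th3}, follow at once from (a) and \eqref{chart}. So we take $N$ large.

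\medskip
\emph{Pointwise bounds.} We use the standard interior estimate
\begin{equation}\label{interior}
|\nabla u(x)|\le C\Big(s^{-2}\int_{B_s(x)}|\nabla u|+s\,\|\Delta u\|_{L^\infty(B_s(x))}\Big).
\end{equation}
Given $x$, let $u$ be $\psi$ minus the terms $\Gamma_jG(\cdot,\xi_j)$ with $\xi_j\in B_{2\e}(x)$. There are at most $C$ such terms. On $B_\e(x)$ we have $|\Delta_gu|\le CN$, and $\int_{B_\e(x)}|\nabla u|\le C\e$ by \eqref{vel}. So $|\nabla u(x)|\le C/\e$. Together with (a), this proves (b).

Fix $\eta>0$ such that $d(\xi_j,\xi_k)\ge20\eta\e$ for $j\ne k$. In the chart at $\xi_j$ let $U_j=\{|z|<\eta\e\}$; the doubled discs $2U_j$ are disjoint. Define
$$\tilde\psi=\psi\quad\text{outside }\textstyle\bigcup_jU_j,\qquad\displaystyle\tilde\psi=\psi+\frac{\Gamma_j}{2\pi}\log\frac{|z|}{\eta\e}\quad\text{on }U_j .$$
This function is continuous, and on $U_j$ it equals $\psi_j+\Gamma_jR(\cdot,0)-\frac{\Gamma_j}{2\pi}\log(\eta\e)$. The bound on $\nabla u$ and the identity $\int\psi=0$ give
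\begin{equation}\label{tilde}
|\nabla\tilde\psi|\le\frac C\e,\qquad\Big|\int\tilde\psi\Big|\le C,\qquad\psi_j(\xi_j)=\tilde\psi(\xi_j)+\frac{\Gamma_j}{2\pi}\log\e+O(1).
\end{equation}
By (a), the left hand side of \eqref{pot} equals $|\tilde\psi(x)|+O(1)$.

\medskip
\emph{Proof of (c).} Let $\ell=0$, so that $\cH(\bx)=\sum_j\Gamma_j\psi_j(\xi_j)+O(N)$. By \eqref{vel} we have $\|\nabla\psi\|_{L^1}\le C/\e$. So \eqref{weak} and \eqref{tilde} yield
$$\sum_j\Gamma_j\tilde\psi(\xi_j)=\Gamma\int\tilde\psi+\int\nabla\tilde\psi\cdot\nabla\psi=O(N).$$
The last relation in \eqref{tilde} now gives the first claim in (c). Since $\cH\to+\infty$ at collisions, a minimizer exists. It is stable, so it satisfies the same estimate, and the second claim follows.

\medskip
\emph{Proof of (d).} Fix $x$, and let $\varphi\ge0$ be a smooth function supported in $B_\e(x)$, with $\int\varphi=1$ and $|\nabla^k\varphi|\le C\e^{-2-k}$ for $k=0,1$. Let $X=\nabla f$, where $-\Delta_gf=\varphi-1$. With $W=(\e+d(\cdot,x))^{-2}$ we have
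$$|X|\le CW^{1/2},\qquad|\nabla X|\le CW,\qquad\int W\le C\log N,$$
and
\begin{equation}\label{test}
\int X\cdot\nabla\psi=\int\varphi\psi=\tilde\psi(x)+O(1).
\end{equation}
With a cut-off, we modify $X$ inside each $2U_j$ so that the new field $\tilde X$ equals the constant vector $a_j=X(\xi_j)$ on $U_j$, in the chart at $\xi_j$. This can be done with $|\nabla\tilde X|\le CW$ and $|\tilde X-X|\le C\e W$. By \eqref{vel} and separation,
\begin{equation}\label{modif}
\int|\tilde X-X||\nabla\psi|\le C\e^2\sum_jW(\xi_j)\le C\log N .
\end{equation}

Let $T=d\psi\otimes d\psi-\frac12|\nabla\psi|^2g$. Away from $Z$,
$$\operatorname{div}(T\tilde X)=\Gamma\,\tilde X\cdot\nabla\psi+T:\nabla\tilde X .$$
The last term vanishes on $U_j$, because $T$ is trace-free and $\tilde X$ is a conformal Killing field there. Outside $\bigcup_jU_j$ it is at most $CNW$ in absolute value.

The flux of $T\tilde X$ through a small circle $\{|z|=s\}$ around $\xi_j$ is conformally invariant, so we may compute it in the Euclidean metric. On this circle $\nabla\psi=-\frac{\Gamma_j}{2\pi}\frac z{s^2}+q_j+O(s)$, where $|q_j|\le C$ by \eqref{force}. Hence the flux tends to $-\Gamma_j\,q_j\cdot a_j$ as $s\to0$. The divergence theorem gives
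$$\Gamma\,\Big|\int\tilde X\cdot\nabla\psi\Big|\le CN\int W+C\sum_j|a_j|\le CN\log N .$$
With \eqref{test} and \eqref{modif} we obtain $|\tilde\psi(x)|\le C\log N$, which is (d).
\end{proof}

\subsection{The case of minimizers}
Let $\ell=0$ and let $\bx$ be a minimizer. All of Subsection \ref{substable} applies, and we may take $N$ large. We claim that
\begin{equation}\label{goal}
\tilde\psi(x)\le\tilde\psi(y)+C\qquad\text{for all }x\in Z,\ y\notin\textstyle\bigcup_jU_j .
\end{equation}
Every point of $\Sigma$ is within $C\e$ of such an $x$ and of such a $y$. So \eqref{goal} and \eqref{tilde} give $|\tilde\psi|\le C$, which is Theorem \ref{th3}.

To prove \eqref{goal} we move the vortex $x=\xi_1$ to $y$. This alone would cost a term of order $\log(d(x,y)/\e)$. We cancel that term by displacing the other vortices. Set
$$f=\Gamma_1\big(G(\cdot,y)-G(\cdot,x)\big),\qquad\lambda=\frac{\Gamma_1^2}{2\pi}\log\frac{d(x,y)}\e,\qquad\varrho=\e+d(\cdot,\{x,y\}).$$
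For a constant $K\ge1$, let $\theta:\Sigma\to[0,1]$ be a smooth function which vanishes within distance $K\e$ of $\{x,y\}$, equals $1$ beyond distance $2K\e$, and satisfies $|\nabla\theta|\le C/\varrho$. Define
$$v=-\Gamma^{-1}\theta\nabla f,\qquad v_k=v(\xi_k),\qquad\xi_k(t)=\exp_{\xi_k}(tv_k)\quad(0\le t\le1).$$
With constants independent of $K$,
\begin{equation}\label{v}
|v|\le C\e^2/\varrho,\qquad|\nabla v|\le C\e^2/\varrho^2,\qquad|v|\le C\e/K .
\end{equation}
We fix $K$ so large that $|v|\le\eta\e$ and $\eta\le K/4$. Along the deformation, the mutual distances of the vortices and their distances to $x$ and $y$ then change at most by a factor $2$. Writing $\varrho_k=\varrho(\xi_k)$, separation gives
\begin{equation}\label{sums}
\sum_k\varrho_k^{-1}\le C\e^{-2},\qquad\sum_k\varrho_k^{-3}\le C\e^{-3},\qquad\sum_k\varrho_k^{-4}\le C\e^{-4}.
\end{equation}
Finally, put
$$\Theta=\Gamma^{-1}\sum_{k\ge2}\Gamma_k\,\theta(\xi_k)|\nabla f(\xi_k)|^2,\qquad F(t)=\cH\big(\xi_1(t),\dots,\xi_N(t)\big),$$
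and note that $\xi_1(t)\equiv x$.

\begin{lemma}\label{screen}
We have $\Theta\ge2\lambda-C$ and $F(1)-F(0)\le\Theta+C$.
\end{lemma}

\begin{proof}
The function $\varphi=\theta|\nabla f|^2$ satisfies $|\nabla\varphi|\le C\varrho^{-3}$. By \eqref{weak} and \eqref{vel},
$$\Big|\Theta-\int\varphi\Big|\le\frac C{N\e}\int\varrho^{-3}\le C .$$
Let $r_*=\min\{d(x,y)/2,r_0\}$. If $r_*\le2K\e$, then $\lambda\le C$ and the first claim is clear. Otherwise consider the two disjoint annuli $\{2K\e<r<r_*\}$, where $r$ is the distance to $x$ or to $y$. On them $\theta=1$ and
$$|\nabla f|^2\ge\frac{\Gamma_1^2}{4\pi^2r^2}-\frac C{r\,d(x,y)} .$$
Each annulus contributes at least $\lambda-C$ to $\int\varphi$. This proves the first claim.

For the second claim, note that $F'(0)=0$ and $F''(0)=Q(v)$. By minimality $Q(Jv)\ge0$. So \eqref{B}, \eqref{v} and \eqref{sums} give
$$\tfrac12F''(0)\le\langle\mathsf Bv,v\rangle\le\Gamma\sum_k\Gamma_k|v_k|^2+C\Big(\sum_k|v_k|\Big)^2\le\Theta+C,$$
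where we used $\theta^2\le\theta$. It remains to bound the Taylor remainder. The terms $h_j$ contribute $O(\sum|v_j|^2)=O(1)$ to it.

For $j\ne k$ let $g_{jk}(t)=G(\xi_j(t),\xi_k(t))$, $d_{jk}=d(\xi_j,\xi_k)$ and $a_{jk}=|v_j|+|v_k|\le d_{jk}$. If $d_{jk}\ge r_0$, then $|g_{jk}'''|\le Ca_{jk}^3$. If $d_{jk}<r_0$, we work in the chart at $\xi_j$. The geodesic equation gives
$$z_j'=v_j+O(|v_j|^2),\qquad z_j''=O(|v_j|^2),\qquad z_j'''=O(|v_j|^3),$$
and likewise for $k$. Differentiating \eqref{chart} three times, we find
$$|g_{jk}'''|\le C\,\frac{|v_j-v_k|^3}{d_{jk}^3}+C\,\frac{a_{jk}^3}{d_{jk}^2}.$$
By separation, \eqref{v} and \eqref{sums},
$$\sum_{j\ne k}\frac{a_{jk}^3}{d_{jk}^2}\le CN\log N\sum_j|v_j|^3\le C\e\log N\le C .$$

In the remaining sum we may assume $\varrho_j\le\varrho_k$ by symmetry. Fix $j$. There are at most $C\varrho_j^2/\e^2$ indices $k$ with $d_{jk}\le\varrho_j/2$, and for these $|v_j-v_k|\le Cd_{jk}\e^2/\varrho_j^2$. For the other indices $|v_j-v_k|\le C\e^2/\varrho_j$, and the sum of $d_{jk}^{-3}$ over them is at most $C/(\e^2\varrho_j)$. Each group contributes at most $C\e^4\varrho_j^{-4}$, and the sum over $j$ is bounded by \eqref{sums}. Hence $\sum_{j\ne k}|g_{jk}'''|\le C$ on $[0,1]$, and the second claim follows.
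\end{proof}

\begin{proof}[Proof of Theorem \ref{th3}]
The competitor $\bx'=(y,\xi_2(1),\dots,\xi_N(1))$ satisfies
$$\cH(\bx')=F(1)+2\sum_{k\ge2}\Gamma_kf(\xi_k(1))+O(1).$$
By \eqref{tilde} and \eqref{chart},
$$\sum_{k\ge2}\Gamma_kf(\xi_k)=\Gamma_1\big(\psi_1(y)-\psi_1(x)\big)=\Gamma_1\big(\tilde\psi(y)-\tilde\psi(x)\big)+\lambda+O(1).$$
By Taylor's formula, \eqref{v} and \eqref{sums},
$$\sum_{k\ge2}\Gamma_k\big(f(\xi_k(1))-f(\xi_k)\big)=-\Theta+O\Big(\sum_k|v_k|^2\varrho_k^{-2}\Big)=-\Theta+O(1).$$
Minimality and Lemma \ref{screen} now give
\begin{align*}
0\le\cH(\bx')-\cH(\bx)&\le2\Gamma_1\big(\tilde\psi(y)-\tilde\psi(x)\big)+2\lambda-\Theta+C\\
&\le2\Gamma_1\big(\tilde\psi(y)-\tilde\psi(x)\big)+C .
\end{align*}
This is \eqref{goal}.
\end{proof}

\section{A decay property}

We now prove Proposition \ref{key}. In this Section the constants may depend on $M$, and $\Sigma$ need not be oriented. By a \emph{datum} we mean a choice of $N,\Gamma_j,h_j,\alpha_i,p_i,\bx,\e$ satisfying \eqref{ass} and the assumptions of that Proposition.

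Let $\D_s(\zeta)$ denote Euclidean discs, $\D_s=\D_s(0)$ and $\D=\D_1$. For $x\in\Sigma$ and $r\le r_0$, we define in the chart at $x$
$$e(x,r)=\frac1{Nr^3}\int_{|z|<r}|\nabla_z\psi|\,dz .$$
The rescaled function $u(\zeta)=\psi(r\zeta)/(Nr^2)$ satisfies
$$\int_\D|\nabla u|=e(x,r),\qquad8\int_{\D_{1/2}}|\nabla u|=e(x,r/2).$$
We first identify its limits.

\begin{lemma}\label{limit}
Consider a sequence of data, points $x_n\in\Sigma$ and radii $r_n\le r_0$, such that $\e_n/r_n\to0$ and $e(x_n,r_n)$ is bounded. Let $u_n$ be the rescaled functions. Then, along a subsequence:
\begin{enumerate}
\item[(i)] the ratios $b_n=\Gamma/N$ converge to some $b$ with $|b|\ge1/M$, and the rescaled conformal factors $\phi_n(r_n\cdot)$ converge uniformly on $\D$ to some $\phi_\infty$;
\item[(ii)] $\nabla u_n\to\nabla u$ in $L^1_{loc}(\D)$, where $u\in W^{2,p}_{loc}(\D)$ for all $p<\infty$;
\item[(iii)] $|\Delta u|\le C_1$, with $C_1$ depending only on $g,\Lambda,M$;
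\item[(iv)] $\Delta u=b\,e^{2\phi_\infty}$ in the open set $\{\nabla u\ne0\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Claim (i) is clear. Let $\zeta_j=z_j/r_n$ be the rescaled positions, and set
$$\omega_n=\frac1{N_nr_n^2}\sum_{\zeta_j\in\D}\Gamma_j\delta_{\zeta_j},\qquad\text{so that}\qquad\Delta u_n=b_ne^{2\phi_n(r_n\cdot)}-\omega_n\quad\text{in }\D .$$
By \eqref{dens}, for all $\zeta$ and $s$,
\begin{equation}\label{noatom}
|\omega_n|(\D_s(\zeta))\le C(s^2+\e_n^2/r_n^2).
\end{equation}
Along a subsequence, $\omega_n$ therefore converges weakly on $\overline\D$ to $\rho\,d\zeta$ with $|\rho|\le C$.

Let $V_n$ and $V$ be the convolutions of $-\frac1{2\pi}\log|\cdot|$ with $\omega_n$ and with $\rho$. The kernel $\zeta/|\zeta|^2$ can be approximated in $L^1_{loc}$ by continuous functions, so $\nabla V_n\to\nabla V$ in $L^1(\D)$. The functions $w_n=u_n-V_n$ have gradients bounded in $L^1(\D)$ and Laplacians bounded in $C^1(\D)$. After subtracting constants and passing to a subsequence, $w_n\to w$ in $C^1_{loc}(\D)$. Then $u=V+w$ satisfies $\Delta u=be^{2\phi_\infty}-\rho$. This gives (ii) and (iii), and in particular $u\in C^1(\D)$.

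We may assume that $\ell$ is constant, and that for each $i$ the source $p_i$ either stays outside $\{|z|<r_n\}$ or has a convergent rescaled position. Let $Y$ be the finite set of these limits, and take a vector field $X\in C_c^\infty(\D\setminus Y)$. For $n$ large and $\zeta_j\in\operatorname{supp}X$ we have $d(\xi_j,p_i)\ge c_Xr_n$ for all $i$. Rescaling \eqref{force} then gives
$$\Big|\nabla w_n(\zeta_j)-\frac1{2\pi}\int_{\zeta'\ne\zeta_j}\frac{\zeta_j-\zeta'}{|\zeta_j-\zeta'|^2}\,d\omega_n(\zeta')\Big|\le\frac{C_X}{N_nr_n^2}\le C_X\frac{\e_n^2}{r_n^2}\to0 .$$
We take the scalar product with $X(\zeta_j)$, integrate against $\omega_n$, and symmetrize:
$$\int X\cdot\nabla w_n\,d\omega_n-\frac1{4\pi}\iint_{\zeta\ne\zeta'}\frac{(X(\zeta)-X(\zeta'))\cdot(\zeta-\zeta')}{|\zeta-\zeta'|^2}\,d\omega_n(\zeta)\,d\omega_n(\zeta')\to0 .$$
The last kernel is bounded, and it is continuous off the diagonal. By \eqref{noatom}, the region $|\zeta-\zeta'|<s$ contributes at most $C_Xs^2+o(1)$. So we may pass to the limit. Undoing the symmetrization, we get $\int X\cdot\nabla u\,\rho\,d\zeta=0$. As $X$ is arbitrary and $Y$ is finite, $\rho\nabla u=0$ a.e. This proves (iv).
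\end{proof}

The next Lemma starts the descent. It is the only place where we use that $\Sigma$ is closed in an essential way.

\begin{lemma}\label{start}
For every $\delta>0$ there is $\e_0>0$ such that $\|\nabla\psi\|_{L^1(\Sigma)}\le\delta N$ for every datum with $\e\le\e_0$.
\end{lemma}

\begin{proof}
Take any sequence of data with $\e_n\to0$. Since $\|\nabla\psi_n\|_{L^1}\le CN_n$, where $\psi_n$ now denotes the $n$-th stream function, Lemma \ref{limit} applies with $r_n=r_0$ and any fixed centre. We use finitely many centres whose discs $\{|z|<r_0/2\}$ cover $\Sigma$. Along a subsequence, $\psi_n/N_n\to u$ in $W^{1,1}(\Sigma)$, where $u\in W^{2,p}(\Sigma)$ and $\Delta_gu=b\ne0$ on $\{\nabla u\ne0\}$.

The second derivatives of a $W^{2,p}$ function vanish a.e.\ on the zero set of its gradient. Therefore
$$0=\int_\Sigma\Delta_gu=b\,\big|\{\nabla u\ne0\}\big| .$$
So $\nabla u\equiv0$, and the claim follows.
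\end{proof}

\begin{lemma}\label{decay}
There are $\delta_0>0$, $r_1\in(0,r_0]$ and $K_0\ge2$ such that, for every datum and every $x\in\Sigma$,
$$K_0\e\le r\le r_1,\quad e(x,r)\le\delta_0\qquad\Longrightarrow\qquad e(x,r/2)\le\delta_0 .$$
\end{lemma}

\begin{proof}
Suppose that $|\Delta u|\le C_1$ in $\D$ and $\int_\D|\nabla u|\le\delta_0$. By \eqref{interior} with $s=\delta_0^{1/3}$, we can fix $\delta_0$ so small that these two conditions imply
\begin{equation}\label{small}
|\nabla u|\le\frac1{64M}\qquad\text{on }\overline{\D}_{3/4}.
\end{equation}

If the Lemma fails for this $\delta_0$, there is a sequence of data with $r_n\to0$, $\e_n/r_n\to0$, $e(x_n,r_n)\le\delta_0$ and $e(x_n,r_n/2)>\delta_0$. Let $u$ be the limit given by Lemma \ref{limit}. It satisfies \eqref{small}, and $\phi_\infty=0$ because $r_n\to0$. Changing the sign of $u$ if necessary, we have $\Delta u=b\ge1/M$ on $\{\nabla u\ne0\}$.

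By the convergence in $L^1(\D_{1/2})$, there is $\zeta_0\in\D_{1/2}$ with $\nabla u(\zeta_0)\ne0$. Let $\zeta_1$ be a maximum point of
$$\Phi(\zeta)=u(\zeta)-\frac b8|\zeta-\zeta_0|^2\qquad\text{on }\overline{\D}_{1/4}(\zeta_0).$$
Suppose that $\zeta_1$ is an interior point. Then $\nabla u(\zeta_1)=\frac b4(\zeta_1-\zeta_0)$. Since $\nabla u(\zeta_0)\ne0$, this forces $\zeta_1\ne\zeta_0$, and hence $\nabla u(\zeta_1)\ne0$. So $u$ is smooth near $\zeta_1$ and $\Delta\Phi=b/2>0$ there, which is impossible at a maximum.

Thus $|\zeta_1-\zeta_0|=1/4$, and $\Phi(\zeta_1)\ge\Phi(\zeta_0)$ gives $u(\zeta_1)-u(\zeta_0)\ge b/128$. So $|\nabla u|\ge b/32$ somewhere on the segment from $\zeta_0$ to $\zeta_1$. This contradicts \eqref{small}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{key}]
By Lemma \ref{start} there is $\e_0\le r_1/K_0$ such that $\e\le\e_0$ implies $e(x,r_1)\le\delta_0$ for all $x$. In this case we apply Lemma \ref{decay} repeatedly, and reach a radius $r\in[K_0\e,2K_0\e)$ with $e(x,r)\le\delta_0$. Since $B_\e(x)\subset\{|z|<2\e\}\subset\{|z|<r\}$, we obtain \eqref{vel}. If $\e>\e_0$, then \eqref{vel} follows from $\|\nabla\psi\|_{L^1}\le CN$.
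\end{proof}

\appendix
\section{Proof of Theorem \ref{th4}}

Rescaling the metric does not change $G$. On the round sphere we have
$$G(x,y)=-\frac1{2\pi}\log\frac{|x-y|}\gamma$$
for an absolute constant $\gamma>0$. With $\Gamma_j=1$, $\ell=0$ and $h_j=0$, the function $\mathcal E-2\pi\cH$ is constant. So the energy bound is Theorem \ref{th2}(c).

Let $\Pi(x)=\prod_k|x-\xi_k|=\gamma^Ne^{-2\pi\psi(x)}$, and let $d_Z(x)=\min_k|x-\xi_k|$. Theorems \ref{th2}(d) and \ref{th3} give
\begin{equation}\label{Pi}
\tau^{-1}\gamma^N\sqrt N\,d_Z(x)\le\Pi(x)\le\tau\,\gamma^N\sqrt N\,d_Z(x)\qquad\text{for all }x\in\mathbb S^2 .
\end{equation}
Here $\tau=N^C$ for a critical point with non-negative Hessian, and $\tau=C$ for a minimizer. Dividing by $|x-\xi_j|$ and letting $x\to\xi_j$, we get
\begin{equation}\label{Pij}
\tau^{-1}\gamma^N\sqrt N\le\prod_{k\ne j}|\xi_j-\xi_k|\le\tau\,\gamma^N\sqrt N .
\end{equation}
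By Theorem \ref{th2}(a), $d_Z\le C/\sqrt N$ everywhere. For any $N$ points, $d_Z\ge c/\sqrt N$ on a set of $\sigma$-measure at least $1/2$. Hence $c\le N\int d_Z^2\,d\sigma\le C$. Inserting \eqref{Pi} and \eqref{Pij} into \eqref{mu}, we find
$$c\,\tau^{-2}\sqrt N\le\mu(\bx)\le C\tau^2\sqrt N ,$$
which proves both statements on $\mu$.

Finally, let $\bx$ be a minimizer. By \eqref{Pi} and \eqref{Pij}, for $x\notin Z$ the $j$-th term in the definition of $\mathcal L$ is comparable to $d_Z(x)/|x-\xi_j|$. The term of a nearest vortex is bounded. By separation, the sum of $|x-\xi_j|^{-1}$ over the other vortices is at most $CN$. So $\mathcal L\le C\sqrt N$. At a point with $d_Z(x)\ge c/\sqrt N$, each of the $N$ terms is at least $c/\sqrt N$, and so $\mathcal L\ge c\sqrt N$. \qed

\end{document}
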